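\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\bias}{\mathrm{bias}}

\title{Isomorphism Testing without Symmetry via Random Binning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To test isomorphism to a fixed Boolean function $f$ is to decide, from a few values of an unknown function, whether it equals $f$ up to a relabeling of the variables or is far from every such relabeling. For which $f$ can this be done with a number of queries independent of the number $n$ of variables? Blais, Weinstein, and Yoshida showed in 2012 that it can be done when $f$ is symmetric in all but boundedly many variables, and conjectured that there are essentially no other examples. We disprove this conjecture. We construct functions whose $n!$ relabelings are at constant distance from one another, and to which isomorphism can be tested with $\mathrm{poly}(1/\epsilon)$ nonadaptive queries. The tester even tolerates a $\mathrm{poly}(\epsilon)$ fraction of errors. We also show that every parity function becomes isomorphism-testable after a vanishing fraction of its values is changed. Our starting point is that one moment of a random binning into four bins certifies that a hidden partition of the variables has nearly as many classes as it claims to have. We then use these classes as coordinates in which to verify a permutation exactly.
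\end{abstract}

\section{Introduction}\label{sec:intro}

A basic question about two Boolean functions is whether they are the same up to the names of their variables. In property testing, one function $f\colon\{0,1\}^n\to\{0,1\}$ is known in advance and the other, $g$, is available through queries. An \emph{$\epsilon$-tester for $f$-isomorphism} accepts with probability at least $2/3$ when $g$ is a relabeling of $f$. It rejects with probability at least $2/3$ when $g$ differs from every relabeling of $f$ on at least an $\epsilon$ fraction of the inputs. A sequence $(f_n)$ is \emph{isomorphism-testable} if for each $\epsilon>0$ there are such testers with a number of queries bounded independently of $n$.

Symmetric functions are isomorphism-testable, since they have only one relabeling. So are juntas, which depend on boundedly many variables~\cite{FKRSS}. The two classes have a common generalization. A function is \emph{$s$-symmetric} if it is invariant under all permutations of some set of $s$ variables, and for bounded $k$ the $(n-k)$-symmetric functions are isomorphism-testable~\cite{BWY,CFGM}. Blais, Weinstein, and Yoshida~\cite{BWY} proposed that this sufficient condition is also necessary.

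\medskip
\noindent\emph{Partial symmetry conjecture}: If $f$ is $\epsilon$-far from every $(n-k)$-symmetric function, then testing $f$-isomorphism requires $\Omega(\log\log k)$ queries.
\medskip

Any lower bound tending to infinity with $k$ would have given a qualitative characterization of the isomorphism-testable functions. Characterizations of this kind do hold for dense graphs and uniform hypergraphs~\cite{Fischer,CFGM}.

In this paper we show that no such lower bound exists. We follow the approach of Levin and Chandrasekaran~\cite{LC26}, who study objects of arbitrary size through their images under random maps between finite sets. Their random binning maps suit our problem, because $q$ queries sort the variables into $2^q$ bins according to the values that the queries assign to them. In their framework, symmetric quantities such as the sum of the squared class sizes of a partition are moments of a binning of fixed size. We use a moment of this kind to check that a partition which the tester cannot learn is nevertheless well spread.

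\subsection{Our Contributions}

Our main result is that a function can be isomorphism-testable while being far from having any symmetry at all.

\begin{theorem}[see Corollary~\ref{cor:rigid}]\label{thm:intro_rigid}
There are absolute constants $c,C>0$ such that for all large $n$ some $f\colon\{0,1\}^n\to\{0,1\}$ has the following properties.
\begin{enumerate}[font=\emph,align=left]
\item[(No symmetry)] Every nonidentity permutation of the variables changes at least a $c$ fraction of the values of $f$. Hence $f$ is $c/2$-far from every $2$-symmetric function.
\item[(Testability)] For every $\epsilon\in(0,1)$ there is a nonadaptive $\epsilon$-tester for $f$-isomorphism with at most $C\epsilon^{-C}$ queries.
\item[(Tolerance)] This tester accepts, with probability at least $2/3$, every function within distance $c\epsilon^{C}$ of a relabeling of $f$.
\end{enumerate}
\end{theorem}

Thus the conjecture fails even for $k=n-2$, and it cannot be repaired by asking the tester to tolerate a small constant fraction of errors. The same construction shows that isomorphism-testability is unstable under small perturbations.

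\begin{theorem}[see Corollary~\ref{cor:parity}]\label{thm:intro_parity}
For all large $n$ and all $k\le n$, the parity $x_1\oplus\cdots\oplus x_k$ is within distance $n^{-1/5}$ of a function $f$ for which $f$-isomorphism has a nonadaptive $\epsilon$-tester with at most $C\epsilon^{-C}$ queries, for every $\epsilon\in(0,1)$.
\end{theorem}

For comparison, testing isomorphism to the parity itself takes $\Omega(\min\{k,n-k\})$ queries~\cite{BBM}. The proofs have three steps, which we now describe.

\subsubsection*{Certifying a Hidden Binning (Section~\ref{sec:binning})}

Suppose that a linear map $H\colon\FF^n\to\FF^K$ is claimed to add up the variables in each of $K$ bins of equal size. A constant number of queries cannot reveal the bin of even one variable. We show that the bias of the single bit $\langle Hz,Hz'\rangle$, for sparse random $z$ and $z'$, controls the number of pairs of variables that share a bin. It therefore certifies that almost all bins are occupied. The bound holds whatever $H$ does on a small set of exceptional variables.

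\subsubsection*{A Rigid System of Polynomials (Section~\ref{sec:rigid})}

Take $K$ to be a small power of $n$. Once most bins are occupied, an error-correcting code turns the bin sums into linear forms that are exactly independent. Products of these forms can index $n$ further forms $L_1,\ldots,L_n$ inside one polynomial of bounded degree. A system of only $K^{O(1)}$ quadratic equations then lets us check that $x\mapsto(L_1(x),\ldots,L_n(x))$ preserves Hamming weight modulo $8$. This forces it to be a permutation of the coordinates.

\subsubsection*{Testable Boolean Functions (Section~\ref{sec:functions})}

The Hamming weight of an input is unaffected by relabeling, so it can serve as an address known to the tester. There are far fewer than $n$ typical weights, but they suffice to hold a locally testable encoding of our small system. This gives a single Boolean function.

\subsection{Related Work}

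Testing isomorphism to a given function was first studied by Fischer, Kindler, Ron, Safra, and Samorodnitsky~\cite{FKRSS}. The closest results to ours are those of Blais, Weinstein, and Yoshida~\cite{BWY} and of Chakraborty, Fischer, Garc\'ia-Soriano, and Matsliah~\cite{CFGM}. They independently gave testers for partially symmetric functions, and both considered the converse. Lower bounds are known for large classes of juntas~\cite{BO}, for almost all functions~\cite{ABCGM}, and for parities~\cite{BBM}. To our knowledge, no isomorphism-testable function far from partial symmetry was known before.

From~\cite{LC26}, and from the representation of symmetric polynomials as moments in~\cite{LC25}, we take the idea behind Section~\ref{sec:binning}. We do not use their theorems, since we need an inequality over $\FF$ that allows adversarial variables. Random partitions of the variables also appear in junta testing~\cite{FKRSS} and in the ``crunching'' method of~\cite{CFGM}. Counting collisions to certify that a distribution is spread out goes back to Goldreich and Ron~\cite{GR}.

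Probabilistically checkable proofs of proximity~\cite{BGHSV,DR} are a standard means of making a property testable by encoding it~\cite{FF,DGG}. We use the strong canonical version of Goldreich, Gur, and Komargodski~\cite{GGK}. In those works the encoding may be chosen freely for each object with the property. Here all the encodings must be relabelings of one function, which is the main difficulty. The use of Hamming weight as an address comes from Bryant's hidden weighted bit function~\cite{Bryant}. Our digit-by-digit summation is modeled on the sum-check protocol~\cite{LFKN}. Lemma~\ref{lem:weight} is a variant of MacWilliams' theorem on weight-preserving maps~\cite{MacWilliams}, proved by weight polarization as in~\cite{Ward}.

Testable properties of dense graphs have tolerant testers~\cite{FN}, with only a polynomial loss~\cite{CS}, while testable properties of strings need not~\cite{FF}. Theorem~\ref{thm:intro_parity} and the lower bound for parities give a separation of the second kind for the set of relabelings of a single function.

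\subsection{Notation}

We identify $\{0,1\}$ with $\FF$. We write $[n]=\{1,\ldots,n\}$, $|x|$ for Hamming weight, and $e_i$ for the standard basis vectors. The distance $\dist$ between two strings or functions is the fraction of places where they differ. For a function $F$ on $\FF^n$ and a permutation $\pi$ of $[n]$, set $F^\pi(x)=F(x_{\pi(1)},\ldots,x_{\pi(n)})$.

The degree of a function is its degree as a polynomial over $\FF$. A nonzero function of degree at most $e$ is nonzero on at least a $2^{-e}$ fraction of the inputs. The derivative $D_vP(x)=P(x+v)+P(x)$ lowers the degree. In particular, if $\deg P\le e$, then for all $x,y_1,\ldots,y_{e+1}$,
\begin{equation}\label{eq:cube}
P(x)=\sum_{0\ne s\in\FF^{e+1}}P(x+s\cdot y),\qquad\text{where } s\cdot y=\textstyle\sum_js_jy_j.
\end{equation}
A \emph{quadratic} is a polynomial of degree at most two with no constant term. For each $N$ we fix a linear map $\Enc_N\colon\FF^N\to\FF^{4N}$ that sends every nonzero vector to a word of relative weight at least $1/10$. Such maps exist by the Gilbert--Varshamov bound. We assume throughout that $n$ is sufficiently large.

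\section{Certifying a Hidden Binning}\label{sec:binning}

This section treats the only statistical estimate that our tester makes. All of its other checks accept a relabeling of $f$ with probability one.

\subsection{Main Results}

As in~\cite{LC26}, a map $\lambda\colon[n]\to[K]$ acts on vectors by summing over its fibers. Over $\FF$ this is the linear map with $e_i\mapsto e_{\lambda(i)}$. More generally, let $\Gamma\subseteq[n]$. We say that a linear map $H\colon\FF^n\to\FF^K$ \emph{agrees with} $\lambda\colon\Gamma\to[K]$ if $He_i=e_{\lambda(i)}$ for all $i\in\Gamma$. The other columns of $H$ are arbitrary.

For $p\in(0,1/2)$, let $z,z'\in\FF^n$ have independent entries, each equal to one with probability $p$. The pair $(z,z')$ is a random binning of the variables into four bins of unequal probabilities. We consider the moment
\[
\bias_p(H)=\EE(-1)^{\langle Hz,Hz'\rangle}.
\]

\begin{proposition}[Collision bound]\label{prop:collision}
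Suppose $H$ agrees with $\lambda\colon\Gamma\to[K]$. Put $n_\kappa=|\lambda^{-1}(\kappa)|$ and $\theta_\kappa=(1-2p)^{n_\kappa}$. Then
\[
\bias_p(H)\le\prod_{\kappa=1}^K\Big(1-\tfrac12(1-\theta_\kappa)^2\Big),
\]
with equality if $\Gamma=[n]$.
\end{proposition}

When all $pn_\kappa$ are small, the product is approximately $\exp(-2p^2\sum_\kappa n_\kappa^2)$. Exceptional variables can only lower the bias, so they cannot conceal collisions among the others.

\begin{corollary}\label{cor:occupied}
Fix $\delta\in(0,1/10)$, let $K\le n$, and set $p=\delta\sqrt K/n$. Suppose $H$ agrees with $\lambda\colon\Gamma\to[K]$.
\begin{enumerate}[font=\emph,align=left]
\item[(Balanced bins)] If $\Gamma=[n]$ and the fiber sizes differ by at most one, then $\bias_p(H)\to e^{-2\delta^2}$ as $K\to\infty$ and $n/K\to\infty$.
\item[(Occupied bins)] If $|\Gamma|\ge(1-\delta)n$ and $\bias_p(H)\ge e^{-2\delta^2(1+\delta)}$, then $|\lambda(\Gamma)|\ge(1-9\delta)K$.
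\end{enumerate}
\end{corollary}

\subsection{Missing Proofs from Section~\ref{sec:binning}}

\begin{proof}[Proof (Proposition~\ref{prop:collision}).]
Condition on $z$, and read bits as integers in exponents. Since $0<1-2p<1$,
\[
\EE_{z'}(-1)^{\langle Hz,Hz'\rangle}=\prod_{i=1}^n(1-2p)^{\langle Hz,He_i\rangle}\le\prod_{i\in\Gamma}(1-2p)^{(Hz)_{\lambda(i)}}=\prod_\kappa\theta_\kappa^{(Hz)_\kappa}.
\]
Now condition only on the entries of $z$ outside $\Gamma$. Each $(Hz)_\kappa$ is then a constant plus the parity of $z$ on $\lambda^{-1}(\kappa)$. These bits are independent, and the $\kappa$th one equals one with probability $(1\pm\theta_\kappa)/2\ge(1-\theta_\kappa)/2$. So the conditional expectation of $\theta_\kappa^{(Hz)_\kappa}$ is at most $1-(1-\theta_\kappa)^2/2$. Both inequalities are equalities when $\Gamma=[n]$.
\end{proof}

\begin{proof}[Proof (Corollary~\ref{cor:occupied}).]
In the first case $1-\theta_\kappa=(1+o(1))2\delta/\sqrt K$ uniformly in $\kappa$, which gives the limit.

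In the second case, Proposition~\ref{prop:collision} and $1-u\le e^{-u}$ give $\sum_\kappa(1-\theta_\kappa)^2\le4\delta^2(1+\delta)$. In particular $\theta_\kappa\ge1-3\delta$. The numbers $s_\kappa=2pn_\kappa$ therefore satisfy
\[
s_\kappa\le-\log\theta_\kappa\le\frac{1-\theta_\kappa}{1-3\delta},\qquad\sum_\kappa s_\kappa\ge2\delta(1-\delta)\sqrt K.
\]
By Cauchy--Schwarz, the number of nonzero $s_\kappa$ is at least
\[
\frac{(\sum_\kappa s_\kappa)^2}{\sum_\kappa s_\kappa^2}\ge\frac{(1-\delta)^2(1-3\delta)^2}{1+\delta}K\ge(1-9\delta)K.\qedhere
\]
\end{proof}

\section{A Rigid System of Polynomials}\label{sec:rigid}

We now construct a polynomial map $F^\circ$ with few coordinates whose relabelings can be recognized exactly from a constant number of bits. Fix an integer $t\ge2$, to be chosen in Section~\ref{sec:functions}. Fix also $k\le n$, which matters only for Theorem~\ref{thm:intro_parity}. Implicit constants may depend on $t$, but not on $n$ or $k$. Set
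\[
m=\lceil n^{1/t}\rceil,\qquad K=32tm,\qquad d=4(t+1),\qquad\delta=\frac1{1000t},\qquad p=\frac{\delta\sqrt K}{n}.
\]

\subsection{The Construction}

Identify $[n]$ with the first $n$ strings $b=(b_1,\ldots,b_t)$ of $[m]^t$ in lexicographic order. Cut $[n]$ into $K$ intervals $I_1,\ldots,I_K$, called \emph{bins}, whose sizes differ by at most one. Group the bins into $8t$ \emph{parts} of $4m$ consecutive bins, and group the parts into two \emph{halves} of $4t$ consecutive parts. We also regard a half as an interval of $[n]$. Let $R\in\FF^{m\times4m}$ be the generator matrix of $\Enc_m$. For each part, we index the columns of $R$ by the bins of that part.

Each half will be described using addresses supplied by the other. Fix a half $B$. Its \emph{address parts} are the $4t$ parts of the other half, which we name $\alpha=(s,j)\in[4]\times[t]$. Introduce formal variables $y_{\alpha,a}$ for $a\in[m]$, and $\ell_b$ for $b\in[m]^t$. Abbreviate $y^{(s)}_b=\prod_{j=1}^ty_{(s,j),b_j}$. A \emph{program} for $B$ is a list of formal polynomials over $\FF$, called \emph{gates}. It begins with the variables $y_{\alpha,a}$ and the \emph{seed}
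\[
T=\sum_{b\in[m]^t}y^{(1)}_b\ell_b,
\]
and it continues by steps of two kinds.
\begin{enumerate}[font=\emph,align=left]
\item[(Arithmetic)] Append a quadratic in the earlier gates.
\item[(Extraction)] Take an earlier gate of the form $W=\sum_ay_{\alpha,a}W_a$, where no $W_a$ involves the variables $y_{\alpha,\cdot}$, and append $W_1,\ldots,W_m$. We say that $W$ is extracted along $\alpha$.
\end{enumerate}

\begin{lemma}[A short program]\label{lem:program}
There is a program for $B$ with $O(m^4)$ gates, all of degree at most $d$, that extracts $T$ along each part $(1,j)$ and contains the gates
\[
Z=\sum_{b\notin B}y^{(1)}_b\ell_b,\qquad X=\sum_{b\in B\cap[k]}\ell_b,\qquad H_\kappa=\sum_{b\in I_\kappa}\ell_b\quad(I_\kappa\subseteq B),
\]
as well as the elementary symmetric polynomials $\sigma_1,\ldots,\sigma_4$ of $(\ell_b)_{b\in B}$.
\end{lemma}

Fix such a program for each half, and let $N=O(m^4)$ be the total number of gates. By appending zero gates we may assume that $N\ge K^2$. We index the coordinates of $u\in\FF^N$ by the gates and impose the following \emph{equations}. Each arithmetic gate equals its defining quadratic in the earlier coordinates. Each extraction gives $u_W=\sum_au_{y_{\alpha,a}}u_{W_a}$. Finally, in both programs,
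\begin{equation}\label{eq:link}
u_Z=0\qquad\text{and}\qquad u_{y_{\alpha,a}}=\sum_{\kappa\in\alpha}R_{a,\kappa}\,u_{H_\kappa}.
\end{equation}
The gates $H_\kappa$ on the right belong to the other program. Altogether there are at most $N$ equations, and each says that some quadratic vanishes.

Define $F^\circ\colon\FF^n\to\FF^N$ by evaluating the gates of the program for each half $B$ at
\[
\ell_b=x_b\ \ (b\in B),\qquad\ell_b=0\ \ (b\notin B),\qquad y_{\alpha,a}=\sum_{\kappa\in\alpha}R_{a,\kappa}\sum_{i\in I_\kappa}x_i.
\]
Then $F^\circ(x)$ satisfies the equations for every $x$. Call a map $F\colon\FF^n\to\FF^N$ \emph{admissible} if all its coordinates have degree at most $d$, the two seed coordinates have degree at most $t+1$, and the coordinates $F_{H_\kappa}$ have degree at most one. Every relabeling of $F^\circ$ is admissible.

\subsection{Main Results}

We access $F$ through \emph{tables}, which are lists of $4N$ quadratics on $\FF^N$. The \emph{coded table} of a list $\Psi$ of at most $N$ quadratics is $\Enc_N\circ\Psi$, where $\Psi$ is padded with zeros. The \emph{scalar table} of one quadratic consists of $4N$ copies of it. A \emph{probe} specifies a table, an entry of that table, and a point $z\in\FF^n$. It returns the value of that entry at $F(z)$.

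\begin{theorem}[Rigidity]\label{thm:rigid}
There are $O(1)$ tables and a randomized nonadaptive procedure making $O(1)$ probes such that the following holds for every admissible $F$. If $F$ is a relabeling of $F^\circ$, the procedure accepts with probability at least $0.99$. Otherwise it rejects with probability at least $0.99$. Each probe is to a fixed table, and its entry is uniformly distributed. Moreover, the $n!$ relabelings of $F^\circ$ are distinct.
\end{theorem}

The proof rests on two statements. For an admissible $F$, write $H=(F_{H_\kappa})_{\kappa\in[K]}$ and $Y_{\alpha,a}=F_{y_{\alpha,a}}$, and suppose that $H$ is linear. Each part $\alpha$ is an address part of exactly one program. Let $\mc W_\alpha$ be the set of gates of that program that do not involve the variables $y_{\alpha,\cdot}$. Call $i\in[n]$ \emph{good} if $He_i=e_\kappa$ for some bin $\kappa$ and, for the part $\alpha$ containing $\kappa$, none of the functions $F_W$ with $W\in\mc W_\alpha$ depends on $x_i$. In this case we call the bin $\kappa$ \emph{occupied}. For a relabeling of $F^\circ$, every variable is good.

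\begin{proposition}[Gates take their formal values]\label{prop:gates}
Let $F$ be admissible with $H$ linear. Suppose that $F(x)$ satisfies the equations for all $x$, and that more than nine tenths of the bins in every part are occupied. Then there are affine functions $L_1,\ldots,L_n$ on $\FF^n$ with the following property. For each half $B$ and each gate $W$ of its program, $F_W$ is obtained from $W$ by substituting $y_{\alpha,a}=Y_{\alpha,a}$, $\ell_b=L_b$ for $b\in B$, and $\ell_b=0$ for $b\notin B$.
\end{proposition}

\begin{lemma}[Weights modulo 8]\label{lem:weight}
An affine map $L\colon\FF^n\to\FF^n$ with $|L(x)|\equiv|x|\pmod8$ for all $x$ is a permutation of the coordinates.
\end{lemma}

\subsection{Missing Proofs from Section~\ref{sec:rigid}}

\begin{proof}[Proof (Lemma~\ref{lem:program}).]
We first describe a general operation. Let $r\le4$, and suppose the program contains
\[
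W^{(0)}=\sum_{b^1,\ldots,b^r}\ \prod_{s=1}^ry^{(s)}_{b^s}\ell_{b^s}.
\]
For $j\in[t]$ and $\mathbf a\in[m]^r$, let the multiplier $\mu_j(\mathbf a)$ be $0$, $1$, or a variable $y_{(s,j),a}$ with this same $j$. For $j=1,\ldots,t$ in turn, extract $W^{(j-1)}$ along $(1,j)$, extract the resulting gates along $(2,j)$, and so on up to $(r,j)$. This gives gates $W_{\mathbf a}$ for $\mathbf a\in[m]^r$. Then append $W^{(j)}=\sum_{\mathbf a}\mu_j(\mathbf a)W_{\mathbf a}$. The extractions are allowed because the earlier multipliers involve no part $(s,j)$. With $O(m^r)$ gates, and no increase in degree, we obtain
\begin{equation}\label{eq:transform}
W^{(t)}=\sum_{b^1,\ldots,b^r}\ \prod_{j=1}^t\mu_j(b^1_j,\ldots,b^r_j)\prod_{s=1}^r\ell_{b^s}.
\end{equation}

Starting from $T$ with $\mu_j(a)=y_{(s,j),a}$, this produces $\sum_by^{(s)}_b\ell_b$ for $s=2,3,4$. Multiplying these gates gives $W^{(0)}$ for every $r\le4$, with degree at most $d$.

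Call a function of $(b^1,\ldots,b^r)$ a \emph{product} if it has the form $\prod_j\mu_j(b^1_j,\ldots,b^r_j)$ with $\FF$-valued factors. Splitting according to the first digit at which two strings differ shows that the indicator of $b<b'$ is a sum of $t$ products. In the same way, the indicator of an interval is a sum of at most $2t$ products. Products are closed under multiplication. Hence the indicator of the event that $b^1<\cdots<b^r$ and all these strings lie in $B$ is a sum of $O(1)$ products.

Applying~\eqref{eq:transform} to each product and adding the results gives $\sigma_r$ with $O(m^4)$ gates. It gives $X$ and each of the $O(m)$ gates $H_\kappa$ with $O(m)$ gates apiece. For $Z$, write the indicator of $b\notin B$ as a sum of products, and use the multipliers $\mu_j(a)y_{(1,j),a}$. Finally, extract $T$ along each part $(1,j)$.
\end{proof}

\begin{proof}[Proof (Proposition~\ref{prop:gates}).]
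Fix a half $B$ and an address part $\alpha$. No nonzero word in the row space of $R$ vanishes on all the occupied bins of $\alpha$. So the columns of $R$ at these bins have rank $m$. Choose one good variable for each such bin. By~\eqref{eq:link}, for each $a$ there is a vector $v_{\alpha,a}$ supported on these variables such that
\[
Y_{\alpha',a'}(v_{\alpha,a})=1\ \text{ if }(\alpha',a')=(\alpha,a),\qquad Y_{\alpha',a'}(v_{\alpha,a})=0\ \text{ otherwise}.
\]
Since these variables are good, $F_W$ is invariant under translation by $v_{\alpha,a}$ whenever $W\in\mc W_\alpha$.

Write $D_{\alpha,a}$ for the derivative in the direction $v_{\alpha,a}$. If $W$ is extracted along $\alpha$, then each $W_a$ lies in $\mc W_\alpha$. Differentiating the extraction equation gives
\begin{equation}\label{eq:extract}
F_{W_a}=D_{\alpha,a}F_W,\qquad\text{and so}\qquad F_W=\sum_aY_{\alpha,a}D_{\alpha,a}F_W.
\end{equation}
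The operator $D_{\alpha,a}$ commutes with other derivatives, and with multiplication by $Y_{\alpha',a'}$ when $\alpha'\ne\alpha$. Applying~\eqref{eq:extract} to $T$ along $(1,1),\ldots,(1,t)$ therefore yields
\[
F_T=\sum_{b\in[m]^t}L^B_b\prod_{j=1}^tY_{(1,j),b_j},\qquad\text{where }L^B_b=D_{(1,1),b_1}\cdots D_{(1,t),b_t}F_T.
\]
Each $L^B_b$ is affine, because $\deg F_T\le t+1$. It is also invariant under every $v_{\alpha,a}$. For $\alpha=(1,j)$, this holds because $D_{(1,j),b_j}F_T$ is the coordinate of $F$ at a gate in $\mc W_\alpha$. For the other address parts, it holds because $T\in\mc W_\alpha$.

We claim that $F_W=W(Y,L^B)$ for every gate $W$ of the program. This is true for the initial gates, and arithmetic steps preserve it. Suppose it holds for a gate $W$ that is extracted along $\alpha$. The functions $W_{a'}(Y,L^B)$ are invariant under $v_{\alpha,a}$, so~\eqref{eq:extract} gives
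\[
F_{W_a}=D_{\alpha,a}\sum_{a'}Y_{\alpha,a'}W_{a'}(Y,L^B)=W_a(Y,L^B).
\]
This proves the claim. For $b\notin B$, applying $D_{(1,1),b_1}\cdots D_{(1,t),b_t}$ to the identity $Z(Y,L^B)=F_Z=0$ gives $L^B_b=0$. It remains to set $L_b=L^B_b$, where $B$ is the half containing $b$.
\end{proof}

\begin{proof}[Proof (Lemma~\ref{lem:weight}).]
Write $L(x)=Ax+c$, and let $\wedge$ denote the entrywise product. For any $c,y_1,y_2,y_3\in\FF^n$ we have
\[
\sum_{s\in\FF^3}(-1)^{|s|}\,|c+s\cdot y|\equiv4\,|y_1\wedge y_2\wedge y_3|\pmod8.
\]
Indeed, a coordinate contributes $\pm4$ if all three $y_j$ equal one there, and contributes zero otherwise. The hypothesis thus gives $|Ax\wedge Ay\wedge Az|\equiv|x\wedge y\wedge z|\pmod2$ for all $x,y,z$. Equivalently, $A^\top(Ax\wedge Ay)=x\wedge y$.

Taking $y=x$ shows that $A^\top=A^{-1}$, so $Ax\wedge Ay=A(x\wedge y)$. The $n$ columns of $A$ are therefore nonzero and have disjoint supports, and $A$ is a permutation matrix. Finally, $|c|\equiv0$ and $|c+e_b|\equiv1\pmod8$ for every $b$, which forces $c=0$.
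\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:rigid}).]
The procedure runs four checks, each with a sufficiently large constant number of independent trials. In one trial, all probes use the same uniformly random entry.
\begin{enumerate}[font=\emph,align=left]
\item[(Equations)] Check that the coded table of the equations vanishes at a uniform point, and that the coded table of the gates $H_\kappa$ vanishes at $0$.

\item[(Weights)] Let $\sigma_i$ and $\sigma_i'$ be the elementary symmetric gates of the two programs. For $r\in\{1,2,4\}$, consider the quadratic $E_r=\sum_{i=0}^ru_{\sigma_i}u_{\sigma'_{r-i}}$, where $u_{\sigma_0}=u_{\sigma_0'}=1$. Using its scalar table, check that $E_r(F(x))=\binom{|x|}r\bmod2$ at a uniform point $x$.

\item[(Good variables)] Choose $i\in[n]$ and $x$ uniformly. Check that the coded table of $(u_{H_\kappa}u_{H_{\kappa'}})_{\kappa<\kappa'}$ vanishes at $e_i$. For every part $\alpha$, probe the scalar table of $\sum_{\kappa\in\alpha}u_{H_\kappa}$ at $e_i$, and the coded table of the gates in $\mc W_\alpha$ at $x$ and $x+e_i$. Check that exactly one of the scalar values is one, and that the two coded values agree for that $\alpha$.

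\item[(Collisions)] Let $S=\sum_\kappa F_{H_\kappa}$ and $Q=\sum_{\kappa<\kappa'}F_{H_\kappa}F_{H_{\kappa'}}$, both available from scalar tables. If $H$ is linear, then
\[
\langle Hz,Hz'\rangle=Q(z+z')+Q(z)+Q(z')+S(z)S(z').
\]
Use this formula to estimate $\bias_p(H)$ by an empirical mean. Check that the estimate exceeds the midpoint of $e^{-2\delta^2(1+\delta)}$ and $e^{-2\delta^2}$.
\end{enumerate}
A relabeling of $F^\circ$ always passes the first three checks. It passes the fourth with probability at least $0.99$, by the first part of Corollary~\ref{cor:occupied}.

For the converse, consider the following four conditions in order.
\begin{enumerate}[(i)]
\item The equations hold at every $x$, and $H$ is linear.
\item The three weight identities hold at every $x$.
\item At least $(1-\delta)n$ variables are good.
\item We have $\bias_p(H)\ge e^{-2\delta^2(1+\delta)}$.
\end{enumerate}
Suppose that one of them fails, and take the first that does. If it is (i) or (ii), a trial of the corresponding check rejects with probability at least $2^{-2d}/10$, since all the functions involved have degree at most $2d$. Suppose it is (iii). For a variable $i$ that is not good, either $He_i$ has weight different from one, or $D_{e_i}F_W$ is a nonzero function of degree less than $d$ for some $W$ in the relevant set $\mc W_\alpha$. So a trial of the third check rejects with probability at least $\delta2^{-d}/10$. If it is (iv), the true bias lies below the threshold by a constant. In each case the procedure rejects with probability at least $0.99$.

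Now suppose that all four conditions hold. Apply Corollary~\ref{cor:occupied} with $\Gamma$ the set of good variables. At most $9\delta K<4m/10$ bins are unoccupied, so Proposition~\ref{prop:gates} applies and gives an affine map $L=(L_1,\ldots,L_n)$. Then $E_r(F(x))$ is the $r$th elementary symmetric polynomial of $L(x)$, which is $\binom{|L(x)|}r\bmod2$. By Lucas' theorem, the parities of $\binom w1,\binom w2,\binom w4$ are the last three binary digits of $w$. Hence (ii) and Lemma~\ref{lem:weight} give a permutation $\pi$ with $L_b(x)=x_{\pi(b)}$. By Proposition~\ref{prop:gates}, the maps $F$ and $(F^\circ)^\pi$ agree at the gates $H_\kappa$. By~\eqref{eq:link} they agree at the gates $y_{\alpha,a}$, and by Proposition~\ref{prop:gates} again they agree at all gates.

Finally, suppose that $(F^\circ)^\pi=F^\circ$. The gates $H_\kappa$ show that $\pi$ preserves each bin. The seed of the half $B$ then gives $\sum_{b\in B}(x_{\pi(b)}+x_b)\prod_jY_{(1,j),b_j}(x)=0$. The forms $Y_{(1,j),a}$ are linearly independent and involve only variables outside $B$. We can therefore set them so as to isolate any one term, while the variables in $B$ remain free. Thus $\pi(b)=b$ for all $b$.
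\end{proof}

\section{Testable Boolean Functions}\label{sec:functions}

It remains to store the tables in one Boolean function, in such a way that a tester can simulate probes and can enforce admissibility.

\subsection{Main Results}

We use two published results. The first provides strong canonical proofs of proximity for good linear codes.

\begin{fact}[{Goldreich--Gur--Komargodski~\cite[Thm.~3.1]{GGK}}]\label{fact:pcpp}
Let $\mc C\subseteq\FF^L$ be a linear code whose rate and relative distance are bounded below by positive constants. There are constants $c>0$ and $C\ge1$ depending only on these bounds, a linear map $\pf\colon\mc C\to\FF^{L'}$ with $L'\le L^C$, and a nonadaptive verifier that reads at most $C$ bits of a pair $(a,w)\in\FF^L\times\FF^{L'}$ and has the following properties. It always accepts $(a,\pf(a))$ for $a\in\mc C$. It rejects any $(a,w)$ with probability at least $c\Delta^C$, where
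\[
\Delta=\min_{a'\in\mc C}\max\{\dist(a,a'),\dist(w,\pf(a'))\}.
\]
It reads each position of $a$ with probability at most $C/L$, and each position of $w$ with probability at most $C/L'$.
\end{fact}

The last property will be needed only for tolerance. The second result is the low-degree test.

\begin{fact}[\cite{AKKLR,BKSSZ}]\label{fact:rm}
For each $e$ there is a constant $C_e$ such that every $P\colon\FF^n\to\FF$ is within distance $C_e\,\PP[D_{y_1}\cdots D_{y_{e+1}}P(x)\ne0]$ of a function of degree at most $e$. Here $x,y_1,\ldots,y_{e+1}$ are independent and uniform.
\end{fact}

For a probability measure $\nu$ on a set of positions, let $\dist_\nu$ denote the measure of the set of positions where two strings differ. Fact~\ref{fact:pcpp} allows us to include any list of quadratics in a locally testable encoding.

\begin{lemma}[Encoding quadratics]\label{lem:encode}
Let $\Phi_1,\ldots,\Phi_{N'}$ be quadratics on $\FF^N$, where $N\ge2$. There are a set $\mc J$, a probability measure $\nu$ on it, and a map $\Pi\colon\FF^N\to\FF^{\mc J}$ with quadratic coordinates such that the following hold with absolute constants.
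\begin{enumerate}[font=\emph,align=left]
\item[(Size)] We have $\nu(j)\ge(NN')^{-C_1}$ for all $j\in\mc J$.
\item[(Blocks)] The strings $\Enc_N(u)$ and $(\Phi_i(u))_i$ are blocks of $\Pi(u)$. Each has mass $1/4$, spread uniformly.
\item[(Test)] A nonadaptive test with $O(1)$ queries always accepts $\Pi(u)$, and rejects any $w$ with probability at least $c\min_u\dist_\nu(w,\Pi(u))^{C_2}$, where $C_2\ge1$. It reads position $j$ with probability $O(\nu(j))$.
\end{enumerate}
\end{lemma}

To the tables of Theorem~\ref{thm:rigid}, add the coded table of all the gates, the coded table of the two seeds, and the scalar table of the sum of the two gates $X$. We call the last one the \emph{parity table}, since its value at $F^\circ(x)$ is $x_1+\cdots+x_k$. Apply Lemma~\ref{lem:encode} to the list of all entries of all tables. Here $NN'=O(m^8)$, and $C_1$ does not depend on $t$. So we can fix $t$ to be an absolute constant for which
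\begin{equation}\label{eq:size}
\nu(j)\ge n^{-1/10}\quad\text{for all }j\in\mc J.
\end{equation}
From now on all constants are absolute, apart from the parameter $\Lambda$ below.

The functions $P_j=\Pi_j\circ F^\circ$ have degree at most $2d$. Let $M$ be the largest odd integer not exceeding $n^{1/3}$. The next lemma says that such a function can be read at any point from its values on one residue class of Hamming weights.

\begin{lemma}[Reading from a residue class]\label{lem:layers}
For a uniform $x\in\FF^n$, each value of $|x|\bmod M$ has probability at most $2/M$. For every $x\in\FF^n$ and $r\in\ZZ_M$, there is a distribution on $y=(y_1,\ldots,y_{2d+1})$ under which $|x+s\cdot y|\equiv r\pmod M$ for all $s\ne0$. If $x$ is uniform and $y$ is then drawn from this distribution, each $x+s\cdot y$ with $s\ne0$ takes any given value with probability at most $2M2^{-n}$.
\end{lemma}

An \emph{allocation} is a surjection $A\colon\ZZ_M\to\mc J$. It defines the Boolean function
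\[
f_A(x)=P_{A(|x|\bmod M)}(x).
\]

\begin{theorem}[Testing isomorphism]\label{thm:test}
Let $\Lambda$ be a constant, and let $A$ be an allocation with $|A^{-1}(j)|\le\Lambda M\nu(j)$ for all $j$. Then for every $\epsilon\in(0,1)$, $f_A$-isomorphism has a nonadaptive $\epsilon$-tester with $O(\epsilon^{-C_2})$ queries.

If in addition $|A^{-1}(j)|\ge M\nu(j)/2$ for all $j$, then there is a constant $c>0$ for which the following hold.
\begin{enumerate}[font=\emph,align=left]
\item[(Tolerance)] The tester accepts with probability at least $2/3$ every function within distance $c\epsilon^{C_2}$ of a relabeling of $f_A$.
\item[(No symmetry)] We have $\dist(f_A,f_A^\pi)\ge c$ for every nonidentity $\pi$.
\end{enumerate}
\end{theorem}

The results of Section~\ref{sec:intro} correspond to two choices of allocation.

\begin{corollary}\label{cor:rigid}
Theorem~\ref{thm:intro_rigid} holds.
\end{corollary}
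\begin{proof}
By~\eqref{eq:size}, the numbers $M\nu(j)$ tend to infinity uniformly. Choose $A$ with each $|A^{-1}(j)|$ within one of $M\nu(j)$, and apply Theorem~\ref{thm:test}. If $h^\pi=h$ for a nonidentity $\pi$, then $c\le\dist(f_A,f_A^\pi)\le2\dist(f_A,h)$.
\end{proof}

\begin{corollary}\label{cor:parity}
Theorem~\ref{thm:intro_parity} holds.
\end{corollary}
\begin{proof}
Give one residue to each $j\in\mc J$, and divide the other residues as evenly as possible among the entries of the parity table. That table has $\nu$-mass $\Omega(1)$, so the first hypothesis of Theorem~\ref{thm:test} holds. The function $f_A$ equals the parity outside at most $|\mc J|\le n^{1/10}$ residue classes. These classes have total probability at most $2n^{1/10}/M\le n^{-1/5}$.
\end{proof}

\subsection{Missing Proofs from Section~\ref{sec:functions}}

\begin{proof}[Proof (Lemma~\ref{lem:encode}).]
Every bit equals its square, so we can write $\Phi_i(u)=\phi_i(u\otimes u)$ with $\phi_i$ linear. Let $\mc C_0$ be the image of $\Enc=\Enc_N$. For $i\in[N']$, let $\mc C_i$ consist of the words
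\[
c_i(U)=\big((\Enc\otimes\Enc)(U),\ \phi_i(U)\mathbf 1\big),\qquad U\in\FF^{N\times N},
\]
where the two components have equal length. These codes have rate at least $1/32$ and relative distance at least $1/200$. Let $\pf_i$ be the maps given by Fact~\ref{fact:pcpp}, and set
\[
\Pi(u)=\Big(\Enc(u),\ \pf_0(\Enc(u)),\ (\Phi_i(u))_i,\ \big(\pf_i(c_i(u\otimes u))\big)_i\Big).
\]
Give each of the four blocks mass $1/4$. Spread it uniformly in the first three blocks. In the fourth, spread it uniformly over $i$ and then uniformly over the $i$th proof.

Given $w=(a,w_0,(\beta_i)_i,(w_i)_i)$, the test runs the verifier for $\mc C_0$ on $(a,w_0)$. It also chooses $i$ uniformly and runs the verifier for $\mc C_i$ on $((a\otimes a,\beta_i\mathbf 1),w_i)$. A bit of $a\otimes a$ costs two queries to $a$. All the claims except soundness are now immediate from Fact~\ref{fact:pcpp}.

Suppose that the test rejects with probability $\gamma$, and put $\gamma_0=(\gamma/c)^{1/C}$ with the constants of Fact~\ref{fact:pcpp}. We show that $w$ is within $O(\gamma_0)$ of some $\Pi(u)$, for which we may assume that $\gamma_0<1/400$. The first verifier gives $u$ such that $a$ and $w_0$ are within $\gamma_0$ of the first two blocks of $\Pi(u)$. Let $\Delta_i$ be the quantity $\Delta$ for the $i$th verifier, attained at $c_i(U_i)$. By Jensen's inequality, the average of the $\Delta_i$ is at most $\gamma_0$.

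If $\Delta_i<1/400$, then $(\Enc\otimes\Enc)(U_i+u\otimes u)$ has relative weight at most $2\Delta_i+2\gamma_0<1/100$. Hence $U_i=u\otimes u$. It follows that $\beta_i=\Phi_i(u)$, and that $w_i$ is within $\Delta_i$ of its value in $\Pi(u)$. The other indices $i$ form a fraction at most $400\gamma_0$. Therefore $\dist_\nu(w,\Pi(u))=O(\gamma_0)$.
\end{proof}

\begin{proof}[Proof (Lemma~\ref{lem:layers}).]
Put $q=2^{2d+1}$. We first show that for any fixed $x$ and uniform $y$, the vector $(|x+s\cdot y|\bmod M)_{s\ne0}$ takes each value in $\ZZ_M^{q-1}$ with probability $(1+o(1))M^{1-q}$, uniformly in $x$ and in the value.

The choice of $y$ sends each variable independently to a uniform $v\in\FF^{2d+1}$. Fix a nonzero $\xi\in\ZZ_M^{q-1}$. Let $\psi(v)=\sum_{s\ne0}\xi_s\langle s,v\rangle\in\ZZ_M$, where the bit $\langle s,v\rangle$ is read as an integer. The Fourier coefficient of our random vector at $\xi$ is a product of $n$ factors, each of modulus $|\EE_v\exp(2\pi\mathrm i\psi(v)/M)|$.

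We have $\psi(0)=0$ and $\sum_v\psi(v)(-1)^{\langle s,v\rangle}=-q\xi_s/2$ for $s\ne0$. Since $M$ is odd, $\psi$ is not constant. So each factor has modulus at most $1-\frac2q(1-\cos\frac\pi M)$, and the Fourier coefficient has modulus at most $\exp(-\Omega(n/M^2))\le\exp(-\Omega(n^{1/3}))$. There are only polynomially many $\xi$, so Fourier inversion proves the assertion. Taking one marginal gives the first claim of the lemma.

Let $\mc E$ be the event that $|x+s\cdot y|\equiv r$ for all $s\ne0$. Given $x$, draw $y$ uniformly subject to $\mc E$. Fix $s\ne0$ and a point $z$ with $|z|\equiv r$. For uniform $x$, the probability that $x+s\cdot y=z$ is
\[
(1+o(1))M^{q-1}\,2^{-n}\,\PP[\mc E\mid x+s\cdot y=z],
\]
where the last probability refers to independent uniform $x$ and $y$. Under this conditioning, $y$ is still uniform and the points of the cube are $z+s'\cdot y$. The event $\mc E$ prescribes the residues of $q-2$ of the points with $s'\ne0$, so its conditional probability is $(1+o(1))M^{2-q}$. This gives the stated bound.
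\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:test}).]
Let $g$ be the function under test. Independently for each $(j,x)\in\mc J\times\FF^n$, choose a uniform residue $r\in A^{-1}(j)$, draw $y$ as in Lemma~\ref{lem:layers}, and define
\[
G_j(x)=\sum_{s\ne0}g(x+s\cdot y).
\]
The tester makes these choices only as it needs them, and one value of $G$ costs $O(1)$ queries to $g$. If $g=f_A^\pi$, then $G=\Pi\circ(F^\circ)^\pi$ by~\eqref{eq:cube}, because relabeling preserves Hamming weight.

For maps into $\FF^{\mc J}$, write $\dist(G,G')=\EE_x\dist_\nu(G(x),G'(x))$. The \emph{corrected value} of $G_j$ at a point $z$ is $\sum_{s\ne0}G_j(z+s\cdot y)$, for fresh uniform $y_1,\ldots,y_{2d+1}$. Suppose that $\dist(G,\Pi\circ F)\le\eta$ for an admissible $F$. Let $(j,z)$ be any random pair in which $j$ takes each value $j_0$ with probability $O(\nu(j_0))$. Each point $z+s\cdot y$ is uniform and independent of $j$, so~\eqref{eq:cube} gives
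\begin{equation}\label{eq:correct}
\PP\big[\text{the corrected value of $G_j$ at $z$ differs from }\Pi_j(F(z))\big]=O(\eta).
\end{equation}

Set $\eta=c_0\epsilon$ for a small constant $c_0$. The tester has three stages, and it accepts if every check in them passes.
\begin{enumerate}[font=\emph,align=left]
\item[(Decode)] Repeat the following $O(\eta^{-C_2})$ times. Run the test of Lemma~\ref{lem:encode} on $G(x)$ for a uniform $x$. Then consider the coded tables of all the gates, of the seeds, and of the gates $H_\kappa$, with $e=d$, $t+1$, and $1$, respectively. For each of them, check that $D_{y_1}\cdots D_{y_{e+1}}G_j(x)=0$ for a uniform entry $j$ of the table and uniform $x,y_1,\ldots,y_{e+1}$.
\item[(Certify)] Run the procedure of Theorem~\ref{thm:rigid}, answering its probes by corrected values.
\item[(Compare)] For $O(1/\epsilon)$ uniform points $x$, check that $g(x)$ equals the corrected value of $G_{A(|x|\bmod M)}$ at $x$.
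\end{enumerate}
The tester is nonadaptive and makes $O(\epsilon^{-C_2})$ queries. It accepts $f_A^\pi$ with probability at least $0.99$.

\smallskip
\noindent\emph{Soundness.} Let $g$ be $\epsilon$-far from every relabeling of $f_A$. Condition on the choices that define $G$. We first claim that if one repetition of the first stage rejects with probability $\gamma$, and $\gamma$ is below a small constant, then
\begin{equation}\label{eq:decode}
\dist(G,\Pi\circ F)=O(\gamma^{1/C_2})\quad\text{for some admissible }F.
\end{equation}

Put $\gamma_1=\gamma^{1/C_2}$, and let $\widetilde F(x)$ minimize $\dist_\nu(G(x),\Pi(u))$ over $u$. Lemma~\ref{lem:encode} and Jensen's inequality give $\dist(G,\Pi\circ\widetilde F)=O(\gamma_1)$. Let $V$ be the restriction of $\widetilde F$ to one of the three sets of gates. Its table has mass $\Omega(1)$ and $\Enc_N$ has relative distance at least $1/10$, so the degree check gives
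\[
\PP[D_{y_1}\cdots D_{y_{e+1}}V(x)\ne0]=O(\gamma_1).
\]
By Fact~\ref{fact:rm}, each scalar function $\langle v,V\rangle$ is within $O(\gamma_1)$ of some $V_v$ of degree at most $e$. The function $V_v+V_{v'}+V_{v+v'}$ is then within $O(\gamma_1)$ of zero, so it is zero. Thus $V_v=\langle v,V^*\rangle$ for a map $V^*$ of degree at most $e$. Averaging over $v$ shows that $\PP[V(x)\ne V^*(x)]=O(\gamma_1)$.

Let $F$ be the map $V^*$ obtained for the set of all gates. Distinct functions of degree at most $d$ are at least $2^{-d}$ apart, so the other two maps $V^*$ are restrictions of $F$. Hence $F$ is admissible, which proves~\eqref{eq:decode}.

There are now three cases. If no admissible $F$ has $\dist(G,\Pi\circ F)\le\eta$, then $\gamma=\Omega(\eta^{C_2})$ and the first stage rejects with probability at least $0.9$. Next, suppose that there is such an $F$ and that it is not a relabeling of $F^\circ$. By~\eqref{eq:correct}, for small $c_0$ all the probes are answered correctly with probability at least $0.99$. The second stage then rejects with probability at least $0.98$.

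Finally, suppose that $F=(F^\circ)^\pi$. The index $A(|x|\bmod M)$ takes each value $j$ with probability at most $2\Lambda\nu(j)$. By~\eqref{eq:correct}, the corrected value in the third stage equals $f_A^\pi(x)$ except with probability $O(\eta)\le\epsilon/2$. Each comparison therefore fails with probability at least $\epsilon/2$, and the third stage rejects with probability at least $0.9$.

\smallskip
\noindent\emph{Tolerance.} Assume now the lower bound on $|A^{-1}(j)|$. Each value $G_j(x)$ requested by the tester has $x$ uniform and independent of $j$, and has $j$ equal to any given $j_0$ with probability $O(\nu(j_0))$. Fix a point $z$ and let $j_0=A(|z|\bmod M)$. By Lemma~\ref{lem:layers}, such a request queries $g$ at $z$ with probability at most
\begin{equation}\label{eq:smooth}
O(\nu(j_0))\cdot\frac1{|A^{-1}(j_0)|}\cdot O(M2^{-n})=O(2^{-n}).
\end{equation}
The direct queries in the third stage are uniform. So if $\dist(g,f_A^\pi)\le c\epsilon^{C_2}$ for a small enough $c$, the tester queries a point where $g$ and $f_A^\pi$ differ with probability at most $0.1$. It thus accepts with probability at least $0.89$.

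\smallskip
\noindent\emph{No symmetry.} Let $\pi$ be a nonidentity permutation. By Theorem~\ref{thm:rigid}, the maps $F^\circ$ and $(F^\circ)^\pi$ are distinct, so they differ on at least a $2^{-d}$ fraction of the inputs. The block $\Enc_N(u)$ of $\Pi$ then shows that $P_j(x)\ne P_j^\pi(x)$ with probability at least $2^{-d}/40$, for independent $j\sim\nu$ and uniform $x$.

Compute $G_j(x)$ from $f_A$ and from $f_A^\pi$ with the same random choices. The results are $P_j(x)$ and $P_j^\pi(x)$. By~\eqref{eq:smooth}, they differ with probability $O(\dist(f_A,f_A^\pi))$. Hence this distance is bounded below by a constant.
\end{proof}

\section{Conclusions}\label{sec:conclusion}

We have shown that testing isomorphism with a constant number of queries does not require any symmetry, which refutes the partial symmetry conjecture. One moment of a random binning gave approximate information about a hidden partition of the variables. Coding and polynomial identities then turned this information into exact verification of a permutation. The following questions remain open.
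\begin{enumerate}[align=left,font=\textbf]
\item[(One-sided error)] Our tester estimates a bias, so it sometimes rejects a relabeling of $f$. Does the conjecture hold for testers that never do so?
\item[(Distance estimation)] Theorem~\ref{thm:intro_rigid} distinguishes distance $\mathrm{poly}(\epsilon)$ from distance $\epsilon$. Suppose the distance to the nearest relabeling of $f$ can be estimated to any fixed additive accuracy with $O(1)$ queries. Must $f$ be close to partially symmetric?
\item[(Low degree)] Our functions use different polynomials on different Hamming weights. Is there a counterexample that is a single polynomial of bounded degree?
\end{enumerate}

\end{document}
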